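\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}
\newcommand{\pH}{{}^{\mathrm p}\mathcal H}\newcommand{\tW}{\widetilde W}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\IC}{IC}
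\DeclareMathOperator{\IH}{IH}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Local systems and Higgs moduli spaces]{Number of $\ell$-adic local systems and intersection cohomology of Higgs moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field and $G$ a split reductive group. We give an exact formula for the number of irreducible $\ell$-adic $G$-local systems on $\overline X$ that are fixed by Frobenius, in terms of the intersection cohomology of the moduli space of $G$-Higgs bundles on $X$ and of its strata. In any family of finite type over $\Z$, the formula holds outside finitely many characteristics and after an extension of bounded degree of the ground field. It extends the unramified counts of Drinfeld and Yu from $GL_n$ to all reductive groups, and from curves to all dimensions. The main step determines, up to roots of unity, the eigenvalues of the Verschiebung on the cohomology of the moduli space of connections. This answers, in large characteristic, a question of Abe and Yu.
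\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective geometrically connected variety over $\F_q$, and $\overline X=X\otimes\overline\F_q$. For a curve, Drinfeld \cite{Dr1} counted the irreducible $\ell$-adic local systems of rank two on $\overline X$ that are fixed by Frobenius. His answer behaves like the number of points of a variety whose dimension is half that of the complex character variety. Deligne \cite{De3} turned this into a set of conjectures. Yu \cite{Yu1} treated every rank with the Arthur--Lafforgue trace formula, and expressed the answer by numbers of stable Higgs bundles; see \cite{Yu2} for generic tame ramification.

In \cite{Yu3}, Yu raised the same question for other reductive groups, and counted the cuspidal representations with generic Deligne--Lusztig types by points of Hitchin stacks. Genericity removes the continuous spectrum on one side and the singularities on the other, so Drinfeld's unramified situation is not covered. When $\dim X>1$ there is no trace formula.

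Deligne also proposed to view the local systems, through their crystalline companions, as the fixed points of a Verschiebung map on a $p$-adic moduli space of connections. Abe and Yu \cite{AY} have constructed this map for $GL_n$ and any liftable $X$, and have proved a Lefschetz formula for it. The problem they leave open \cite[\S1.2.1]{AY} is to understand its action on cohomology, and to relate it to the action of Frobenius on the cohomology of the moduli space of Higgs bundles. In this article we establish such a relation in large characteristic, for all $X$ and all reductive groups, and we deduce a counting formula.

\subsection{Main theorems}
We fix a split connected reductive group $G$ over $\Z$ and a prime $\ell$. Traces on cohomology are alternating traces.

\subsubsection{Moduli spaces of Higgs bundles}
Let $M_0$ be the moduli space of semistable $G$-Higgs bundles on $\overline X$ with vanishing rational Chern classes (see \S\ref{notation}). Let $j:M_0^s\to M_0$ be the stable locus, where the automorphism group of the polystable representative is finite modulo the center of $G$. In the Grothendieck group, any constructible complex $\mathcal F$ on $M_0$ has a unique expansion
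\begin{equation}\label{expansion}
[\mathcal F]=\sum_i n_i\,[\IC(W_i,\cL_i)],\qquad n_i\in\Z,
\end{equation}
where $W_i\subseteq M_0$ is closed and irreducible, and $\cL_i$ is an irreducible local system on a dense open subset of $W_i$. Suppose that every $\dim W_i$ is even and that every $\cL_i$ has finite monodromy. Choose models of the $(W_i,\cL_i)$ over a finite extension of $\F_q$, still with finite monodromy. When $\F_{q^m}$ contains this extension, put
\begin{equation}
\mathsf H_m(\mathcal F)=\sum_i n_i\,q^{-m\dim W_i/2}\,\Tr\bigl(\Fr_{q^m},\IH_c^*(W_i,\cL_i)\bigr).
\end{equation}
For $m$ divisible enough, this is independent of the models.

\subsubsection{Number of local systems}
A $G$-local system on $\overline X$ is a conjugacy class of continuous homomorphisms $\pi_1(\overline X)\to G(\overline\Q_\ell)$. It is semisimple if the Zariski closure of the image is reductive, and irreducible if the image lies in no proper parabolic subgroup. Let $e^{\rm ss}_G(X,m)$ and $e^{\rm irr}_G(X,m)$ be the numbers of semisimple and of irreducible $G$-local systems fixed by the $m$-th power of Frobenius.

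\begin{theorem}\label{main}
Let $\mathcal X\to B$ be a smooth projective morphism with geometrically connected fibers, where $B$ is of finite type over $\Z$. There is an integer $D\geq1$ with the following property. Let $q$ be prime to $D$ and let $X$ be the fiber at a point of $B(\F_q)$. Then, in the expansions \eqref{expansion} of $j_!\overline\Q_\ell$ and of $\overline\Q_\ell$, every $\dim W_i$ is even and every $\cL_i$ has finite monodromy. For suitable models over $\F_{q^D}$ and every multiple $m$ of $D$, we have
\[
e^{\rm irr}_G(X,m)=\mathsf H_m(j_!\overline\Q_\ell),\qquad e^{\rm ss}_G(X,m)=\mathsf H_m(\overline\Q_\ell).
\]
\end{theorem}

For example, if $M_0$ is a rational homology manifold of pure dimension $2r$, the second formula reads $e^{\rm ss}_G(X,m)=q^{-mr}|M_0(\F_{q^m})|$. Applying the theorem to the family of tricanonical curves, we get Drinfeld's count for all reductive groups.

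\begin{coro}
For every $g\geq2$ there is an integer $D$, depending only on $G$, $g$ and $\ell$, such that the formulas of Theorem \ref{main} hold for every curve of genus $g$ over every finite field of characteristic prime to $D$.
\end{coro}

\begin{remark}
The condition on $m$ cannot be dropped. Let $G=\Gm$, and let $X$ be the quotient of a smooth complete intersection surface by a free action of the constant group $\Z/u$. Then $e^{\rm irr}_G(X,m)=u$, whereas $M_0=\mu_u$. The condition on the characteristic comes from spreading out from $\C$, and we do not make $D$ explicit. Ramified local systems and automorphic multiplicities are not treated here.
\end{remark}

\subsection{Some auxiliary results}
\subsubsection{The complex moduli space}
Over $\C$, the space $M_0$ has finitely many analytic types of singularities, and the locus of each type has even dimension (Theorem \ref{types}). These loci have canonical finite covers $\tW_\tau$, which satisfy a support theorem for the Hitchin map $h$ (Theorem \ref{support}).

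\subsubsection{Verschiebung and Frobenius}
The Cartier transform and the family of $\lambda$-connections give an operator $\Phi$ on the cohomology of $M_0$ and on the intersection cohomology of the $\tW_\tau$. It is defined on the level of sheaves on the Hitchin base. Let $\varphi$ be the geometric Frobenius.

\begin{theorem}[Proposition \ref{versch} and Theorem \ref{adams}]
In the situation of \S\ref{spread}, the Verschiebung acts on cohomology by $\Phi$. If $\dim\tW_\tau=2r$, then $q^{-r-j}\varphi\Phi$ has finite order on $\pH^j(Rh_*\IC_{\tW_\tau})$.
\end{theorem}

For $G=\Gm$ this is the familiar fact that Verschiebung and Frobenius compose to multiplication by $q$ on an abelian variety. The factor $q^{-m\dim W_i/2}$ in Theorem \ref{main} will come from the relative hard Lefschetz theorem.

\subsection{Outline of the article}
Section \ref{complex} takes place over $\C$. The support theorem adapts the freeness argument of Ng\^o \cite{Ngo}, which Maulik and Shen \cite{MS} extended to intersection complexes.

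In Section \ref{cartier} we construct $\Phi$. For $GL_n$, curves and coprime degree, this operator is due to de Cataldo, Maulik, Shen and Zhang \cite{dCMSZ}; see also \cite{dCZ}. We need the Ogus--Vologodsky transform \cite{OV} on a neighborhood of the nilpotent cone. For curves this is due to Groechenig \cite{Gr} and Chen--Zhu \cite{CZ}, and for abelian varieties to Hao \cite{Hao}. We include a proof in the generality we need.

In Section \ref{comparison} we compare $\Phi$ with Frobenius.

In Section \ref{counting} we show that the trace of $\Phi$ counts local systems, and we prove Theorem \ref{main}. The plan of that section, including the use of weights to prove nondegeneracy, is the one of \cite{De3,AY}. We give the proofs because we need general $G$, and we need the cohomology of the special fiber.

\section{Higgs bundles over the complex numbers}\label{complex}
In this section $X$ is a smooth connected complex projective variety of dimension $d\geq1$.

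\subsection{Notation}\label{notation}
Fix an embedding $G\subseteq GL_n$ that sends a split maximal torus $T$ to diagonal matrices. Let $\pr:\mathfrak{gl}_n\to\mathfrak g$ be the orthogonal projection for the trace form. It is $G$-equivariant, and it sends diagonal matrices to $\mathfrak t$. Fix $N\geq1$ such that $N\pr$ sends integral diagonal matrices to $X_*(T)$.

Let $\mathfrak M\to\A^1$ be the stack of $G$-bundles with an integrable $\lambda$-connection whose associated object of rank $n$ is semistable with vanishing rational Chern classes. Let $M$ be its moduli space. The subscripts $0$ and $1$ denote the fibers at $\lambda=0$ and $\lambda=1$. Let $M_{\rm B}$ be the affine character variety. Throughout the article, $Z$ is either $M$ or the complement of the stable locus, with its reduced structure, and $\mathfrak Z$ is its reduced inverse image in $\mathfrak M$. We define $Z_{\rm B}$ likewise.

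Let $\cA=\bigoplus_{i=1}^nH^0(X,\Sym^i\Omega^1_X)$, with its contracting action of $\Gm$. Let $h:Z_0\to\cA$ be the characteristic polynomial, and $Z_a=h^{-1}(a)$. Let $\eta$ be the tautological form on $T^*X$. The spectral scheme $Y\subseteq T^*X\times\cA$ is defined by the equation $\eta^n+a_1\eta^{n-1}+\dots+a_n=0$ in $\Sym^n\Omega^1_X$. It is finite over $X\times\cA$.

The germ of a variety at a closed point means its henselization. We use the following results of Simpson (\cite[Theorem 2]{Si1}, \cite[II, \S\S6, 9, 10]{Si2}, \cite[\S\S4, 9, 10]{Si3}).
\begin{enumerate}
\item[(S1)] Semistable sheaves with $\lambda$-connection and vanishing Chern classes are locally free. The stack $\mathfrak M$ is the quotient of a scheme by a general linear group, and $M$ is the quasi-projective good quotient. The map from $M$ to its analogue for $GL_n$ is finite, and $h$ is proper.
\item[(S2)] The map $Z\to\A^1$ is \'etale locally a product. There are homeomorphisms $Z_0\cong Z_1\cong Z_{\rm B}$, and corresponding points have isomorphic germs.
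\item[(S3)] At a polystable object $E$, the formal completion of $\mathfrak M_\lambda$ is that of $[\mathsf C/\Aut E]$, where $\mathsf C\subseteq H^1(X,\ad E)$ is a quadratic cone. Hence the germ of $Z_\lambda$ is that of a weighted cone at its vertex.
\end{enumerate}
The local isomorphisms in (S2) come from equivariant isomorphisms of the formal slices in (S3). They therefore respect the stable locus, and (S2) holds for both choices of $Z$.

\subsection{Twisting by line bundles on the spectral scheme}\label{twisting}
For $G=GL_n$, a line bundle on $Y_a$ acts on Higgs bundles by tensor product. The next lemma extends this to $G$. Let $\mathfrak C$ be the reduced variety of commuting $d$-tuples $\theta$ in $\mathfrak g$. Let $\mathcal G\to\mathfrak C$ be the smooth group scheme of units of the algebra $\cO[y_1,\dots,y_d]/(\det(y_i-\theta_i))_{i}$.

\begin{lemm}\label{Pi}
There is a $G$-equivariant homomorphism $\Pi:\mathcal G\to G\times\mathfrak C$ with differential $g\mapsto N\pr g(\theta)$. At any point, $\Pi(g)$ centralizes $\theta$ and depends only on the matrix $u=g(\theta)$. It equals $u^N$ if $u$ is the exponential of a nilpotent element of $\mathfrak g$.
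\end{lemm}
\begin{proof}
Choose a logarithm of $u$ in $\C[\theta]$, and put $\Pi(g)=\exp(N\pr\log u)$. Two choices differ by $2\pi i\sum n_ke_k$, where $n_k\in\Z$ and the $e_k$ are the minimal idempotents of $\C[\theta]$. If we conjugate the semisimple part of $\theta$ into $\mathfrak t^d$, the $e_k$ become diagonal. So $\Pi(g)$ is well defined, by the choice of $N$. It depends only on $u$, since we may take $\log u\in\C[u]$.

Let $x,x'\in\C[\theta]$. By equivariance, $\pr x$ commutes with $\theta$, hence with $x'$, hence with $\pr x'$. Thus $\Pi$ is a homomorphism to the centralizer of $\theta$. It is holomorphic, as $\log u$ can be chosen holomorphically near any point. Write $u=(\sum u_ke_k)u'$ with $u'$ unipotent. Then $\Pi(g)=\prod_ku_k^{N\pr e_k}\cdot\exp(N\pr\log u')$, so the graph of $\Pi$ is constructible. Therefore $\Pi$ is algebraic. The other assertions follow from the definition.
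\end{proof}

Let $(E,\theta)$ be a Higgs bundle over a reduced base, with characteristic polynomial $a$. A line bundle $\cL$ on $Y_a$ is trivial over the members of an open cover of $X$; let $g_{ij}$ be its transition functions. Regluing $E$ by the $\Pi(g_{ij})$ gives a Higgs bundle $E\otimes\cL$. We will use the following observation several times.
\begin{enumerate}
\item[(U)] If two open substacks of a stack are universally closed over a base, then the set of points of the base over which they coincide is open.
\end{enumerate}
By (U), the elements of $J_a=\mathrm{Pic}^0(Y_a)$ that preserve the fiber of $\mathfrak M_0$ form an open subgroup, which is all of $J_a$. Twisting preserves automorphism groups, so $J_a$ acts on $Z_a$.

The compact torus $\mathbb T_a=H^1(Y_a,\mathbb R)/H^1(Y_a,\Z)$ maps to $J_a$, and this map is an isomorphism on $H_1$. Local systems on $Y_a$ extend to the part of $Y$ above a small ball $\mathbb B$ around $a$. So $\mathbb T_a$ acts on all of $h^{-1}(\mathbb B)$, by analytic automorphisms over $\mathbb B$.

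\begin{prop}\label{orbits}
Let $S\subseteq\cA$ be irreducible of dimension $s$, and let $a\in S$ be general. The Zariski closure of every $\mathbb T_a$-orbit in $Z_a$ has dimension at least $s$.
\end{prop}
\begin{proof}
Let $Y^0$ be a resolution of $(Y_S)_{\rm red}$, and $Y^1$ a resolution of $(Y^0\times_YY^0)_{\rm red}$. Choose an alteration $\widetilde X\to X\times S$ with maps $\mu_1,\dots,\mu_n:\widetilde X\to Y^0$ such that the forms $\eta_k=\mu_k^*\eta$ are the roots of the characteristic polynomial. After replacing $S$ by an \'etale open set, $Y^0$, $Y^1$ and $\widetilde X$ are smooth and projective over $S$, and $\widetilde X$ has connected fibers.

Holomorphic forms on a projective manifold are closed, so $d\eta$ vanishes on the fibers of $Y^0$ and $Y^1$. Contracting $d\eta$ with local lifts of $v\in T_aS$ therefore gives a well-defined holomorphic form $\eta_v$ on $Y^0_a$, whose two pullbacks to $Y^1_a$ agree. By \cite[8.2.5]{De1}, its class comes from $H^1(Y_a,\C)$. Moreover $\mu_k^*\eta_v=\partial_v\eta_k$ wherever $\widetilde X\to X\times S$ is \'etale.

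Let $(E,\theta)\in Z_a$ be polystable. After renumbering, the semisimple part of $\theta$ is generically conjugate to $\underline\eta=\mathrm{diag}(\eta_k)$, which takes values in $\mathfrak t$. Let $L$ be the centralizer of $\underline\eta$. It is a Levi subgroup, and we choose a parabolic subgroup with Levi factor $L$. As $a$ is general, $\underline\eta$ takes values in the center $\mathfrak z$ of $\mathfrak l$ over all of $S$. Hence so does $\partial_v\underline\eta$.

Let $\widetilde C\subseteq\widetilde X_a$ be a general complete intersection curve. The frames in which the semisimple part of $\theta$ equals $\underline\eta$ give a generic reduction of $E|_{\widetilde C}$ to $L$. The induced parabolic reduction extends to $\widetilde C$, and gives an $L^{\rm ab}$-bundle $\delta(E)$. By the formula for $\Pi$,
\[
\delta(E\otimes\cL)=\delta(E)+\kappa(\cL),
\]
where $\kappa:J_a\to\mathrm{Jac}(\widetilde C)\otimes X_*(L^{\rm ab})$ sends $\cL$ to the image of $(\mu_k^*\cL)_k$ under $N\pr$. So the stabilizer of $E$ lies in $\ker\kappa$.

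On $H_1(-,\C)$, the map $\kappa$ sends a lift of $\eta_v$ to $N\partial_v\underline\eta\in H^{1,0}(\widetilde C)\otimes\mathfrak z$. This is nonzero for $v\neq0$, because $\underline\eta$ determines $a$ and $H^1(\widetilde X_a)\to H^1(\widetilde C)$ is injective. Thus the abelian variety $\kappa(J_a)=\kappa(\mathbb T_a)$ has dimension at least $s$.
\end{proof}

\subsection{Types of singularities}
The \emph{type} of a point is the isomorphism class of its germ. By strong approximation \cite[Theorem 6.1]{Ar}, there is an integer $u$ such that the type of any point of $Z_0\sqcup Z_{\rm B}$ is determined by its $u$-th infinitesimal neighborhood. So having the same type is a constructible equivalence relation. Let $W_\tau\subseteq Z_0$ be the locus of type $\tau$. A constructible union of such loci is called \emph{saturated}. The closure of a saturated set is saturated, and so is the union of the components of this closure of any given dimension.

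\begin{theorem}\label{types}
\begin{enumerate}
\item A nonempty saturated set $W\subseteq Z_0$ has even dimension, and the fibers of $h|_W$ have dimension at most $\frac12\dim W$.
\item There are finitely many types. Each $W_\tau$ is locally closed, smooth and equidimensional, and $Z_0$ is \'etale locally a product along $W_\tau$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We may assume that $W$ is closed of pure dimension $w$. It is stable under $\Gm$, so $H^*(W)=H^*(W\cap h^{-1}(0))$. By (S2), $W$ is homeomorphic to a closed subvariety of the affine variety $Z_{\rm B}$. Hence this cohomology vanishes above degree $w$. Since $W\cap h^{-1}(0)$ is projective, its dimension is at most $w/2$. By semicontinuity and contraction, the same holds for all fibers.

Let $W'$ be a component of $W$ and $s=\dim h(W')$. We have just seen that $w-s\leq w/2$. The torus $\mathbb T_a$ is connected and preserves types, so it preserves $W'\cap Z_a$. Proposition \ref{orbits} gives $w-s\geq s$. Therefore $w=2s$.

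(2) The classes of a constructible equivalence relation are the fibers of a constructible map. If there were infinitely many types, the image of this map would contain a curve over which all fibers have the same dimension $w$. We would obtain saturated sets of dimensions $w$ and $w+1$, contrary to (1). By Ephraim's theorem \cite{Ep}, the locus of a given analytic type in a reduced complex space is a submanifold, along which the space is locally a product. Artin approximation gives the \'etale statement.
\end{proof}

\subsubsection{A canonical d\'evissage}\label{devissage}
This paragraph applies over any algebraically closed field, provided that the germs are weighted cones and Theorem \ref{types}(2) holds.

Start with the perverse cohomology sheaves of $\Q_{\ell,Z_0}$. For such a sheaf $\mathcal F$, let $j$ be the inclusion of the type loci of maximal dimension in its support. Let $\mathcal F'$ be the image of ${}^{\rm p}j_!j^*\mathcal F\to\mathcal F$, and $\mathcal F''$ the kernel of $\mathcal F'\to j_{!*}j^*\mathcal F$. Repeat with $\mathcal F/\mathcal F'$ and $\mathcal F''$, whose supports are smaller. This breaks $\Q_{\ell,Z_0}$ into finitely many shifted complexes $\IC(\overline W_\tau,\cE)$. All steps commute with smooth pullback, up to shift. In particular each $\cE$ is lisse on $W_\tau$, and isomorphisms of germs act on its stalks.

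Fix a model germ for each type $\tau$. Let $\mathsf E$ be the stalk of $\cE$ on the model. Let $\Gamma_\tau$ be the image of the automorphism group of the model in the product of the groups $GL(\mathsf E)$.

\begin{lemm}
The group $\Gamma_\tau$ is finite.
\end{lemm}
\begin{proof}
A family of automorphisms parametrized by a smooth connected variety gives an automorphism of a constant sheaf, so all its members act in the same way. Take $u$ larger than the weights of the generators of the cone. If $g$ is the identity modulo $\mathfrak m^u$, then the family $t^{-1}gt$, $t\in\Gm$, extends to $t=0$ by the identity. So the action factors through the image $H$ of the automorphism group in $\Aut(\cO/\mathfrak m^u)$.

By strong approximation, $H$ is the image of $\Aut(\cO/\mathfrak m^{u'})$ for some $u'$, and this remains true over every algebraically closed extension. Hence $H$ is an algebraic group, and the geometric generic point of $H^0$ lifts to an automorphism. Spreading it out, we see that the action is constant on a dense open subset of $H^0$. So $H^0$ acts trivially.
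\end{proof}

The trivializations of the stalks induced by isomorphisms with the model form a $\Gamma_\tau$-torsor over $W_\tau$. They are locally constant because of the product structure. Let $\tW_\tau$ be the normalization of $\overline W_\tau$ in this torsor. Omitting direct images by finite maps, we have
\begin{equation}\label{invariants}
\IC(\overline W_\tau,\cE)=(\IC_{\tW_\tau}\otimes\mathsf E)^{\Gamma_\tau}.
\end{equation}
Every isomorphism between \'etale open sets, and every family of such isomorphisms, lifts canonically to the $\tW_\tau$. The lift commutes with $\Gamma_\tau$ and is compatible with \eqref{invariants}.

By (S2), the same constructions can be made on $Z$, using the germs of the fibers of $Z\to\A^1$. The results are \'etale locally products over $\A^1$.

\subsection{A support theorem}\label{supportsec}
Let $\tW$ be a union of components of $\tW_\tau$, of dimension $2r$. Put $P=\IC_{\tW}$ and $K=Rh_*P$. Let $\xi$ be the class of an ample line bundle on $Z_0$. Let $i:S\to\cA$ be the support of a simple summand of $K$, let $s=\dim S$, and let $a\in S$ be general. Put
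\[
V^j=\mathrm{im}\bigl(\cH^{j-s}(i^!K)_a\longrightarrow\cH^{j-s}(K)_a\bigr),\qquad V=\bigoplus_jV^j .
\]
By the decomposition theorem \cite{BBD}, $V^j$ is the fiber at $a$ of the summand of $\pH^j(K)$ with strict support $S$. The ring $H^*(Z_a)$ acts on $V$, and Verdier duality gives a perfect pairing $\langle\,,\rangle$ between $V^j$ and $V^{-j}$.

Choose a connected pointed variety $A$ and a line bundle $\mathcal P$ on $Y_a\times A$, trivial at the base point, such that $H_1(A,\Q)\to H_1(J_a,\Q)$ is onto. A rigidified Picard group will do. Twisting by $\mathcal P$ and the K\"unneth formula give a map
\[
o:H^1(Z_a)\longrightarrow H^1(A)\otimes H^0(Z_a).
\]

\begin{theorem}\label{support}
\begin{enumerate}
\item The space $V$ is generated by $V^{-s}$ under $H^1(Z_a)$. The kernel of $o$ acts by zero on $V$, and $\xi$ acts as an element of $H^1(Z_a)\cdot H^1(Z_a)$.
\item The map $P\to\omega_{\tW}[-2r]$ embeds $\cH^{-2s}(i^!K)_a$ as a rational subspace of the vector space with basis the $r$-dimensional components of $\tW_a$. The form $\langle x,\xi^sy\rangle$ is rational and definite on the quotient $V^{-s}$.
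\end{enumerate}
\end{theorem}
\begin{proof}
For $k>-2r$, the support of $\cH^k(P)$ lies over a saturated set of dimension less than $-k$. By Theorem \ref{types}(1), the cone of $\Q[2r]\to P$ has no cohomology on $\tW_a$ in degrees $\geq0$. Since $\dim\tW_a\leq r$, we get $H^k(\tW_a,P)=0$ for $k>0$, and $H^{2r}(\tW_a,\Q)\to H^0(\tW_a,P)$ is onto. The first fact and duality give $V^j=0$ for $|j|>s$. The dual of the second fact is the embedding in (2). Thus $V^{-s}$ consists of Hodge classes, and it is primitive because $V^{s+2}=0$. The form $\langle x,\xi^sy\rangle$ polarizes the primitive part \cite[Th\'eor\`eme 5.3.1]{Sa}. This proves (2).

For (1), we work on one connected component of $Z_a$ and assume $V\neq0$. A finite cover of $\mathbb T_a$ acts on $\tW$ above $\mathbb B$. So each $\gamma\in H_1(\mathbb T_a,\Q)$ gives an endomorphism $\iota_\gamma$ of degree $-1$ of $K|_{\mathbb B}$, which preserves $V$. These operators anticommute and satisfy the Leibniz rule.

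The component contains a closed $J_a$-orbit. It is an abelian variety, of dimension $e\geq s$ by Proposition \ref{orbits}, and $\xi$ is ample on it. Hence the alternating form $(\gamma,\gamma')\mapsto\iota_\gamma\iota_{\gamma'}\xi$ has rank $2e$. We can therefore find $\gamma_1,\dots,\gamma_{2e}$ and $\alpha_1,\dots,\alpha_{2e}\in H^1(Z_a)$, spanning the same space as the $\iota_{\gamma_k}\xi$, such that $\iota_{\gamma_k}\alpha_l=\delta_{kl}$. The $\iota_{\gamma_k}$ and the $\alpha_l$ generate a Clifford algebra acting on $V$, so
\[
V=\textstyle\bigwedge^*(\alpha_1,\dots,\alpha_{2e})\otimes V_0,\qquad V_0=\bigcap_k\ker\iota_{\gamma_k}.
\]
As $V$ lies in degrees $[-s,s]$, we must have $e=s$ and $V_0=V^{-s}$.

A class of positive degree killed by all $\iota_{\gamma_k}$ maps $V_0$ to $V_0$, so it acts by zero on $V_0$, and then on $V$. This applies to $\ker o$. It also applies to $\xi-\sum c_{kl}\alpha_k\alpha_l$ for suitable constants $c_{kl}$.
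\end{proof}

\section{The Cartier transform and the operator \texorpdfstring{$\Phi$}{Phi}}\label{cartier}
\subsection{Spreading out}\label{spread}
We need one more constant. Let $\Theta\subseteq Z_1\times Z$ be the closure of the set of pairs $(x,tx)$ with $t\in\Gm$. Apply Langton's theorem \cite[\S5]{La1} to the families $(E,t\nabla)$ over discrete valuation rings. Together with (S1), it shows that $\Theta\to Z_1\times\A^1$ is proper. Elementary modifications preserve the nilpotence of a Higgs field. So there is an integer $\nu$ such that
\begin{equation}\label{nu}
\text{the $\nu$-th powers of the coordinates of $h$ vanish on the scheme $\Theta\cap\{\lambda=0\}$.}
\end{equation}

We descend all the preceding objects to a smooth $\Z$-algebra $R\subseteq\C$, in which $\ell$, $N$ and the primes $\leq4n\nu$ are invertible. After enlarging $R$ we may assume the following.
\begin{enumerate}
\item[(a)] The fibers of $\mathfrak Z$ and $Z$ over $R$ are the stacks and moduli spaces attached to the fibers of $X$. Here we use boundedness in mixed characteristic \cite{La1}. We also use that the higher cohomology of a Chevalley group in a finitely generated algebra vanishes after inverting an integer \cite[\S5]{FvdK}, so that invariants commute with base change.
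\item[(b)] The statements (S1) and \eqref{nu}, the properness of $\Theta$, Lemma \ref{Pi}, Theorem \ref{types}, and the local product and cone structures hold over $R$.
\item[(c)] The d\'evissage of \S\ref{devissage}, the complexes $K$, their supports, and the maps in Theorem \ref{support} commute with base change \cite[\S6.1]{BBD}. The components of $\tW_\tau$ are the monodromy covers of $\bigoplus\cE$, so they specialize as well. Thus Theorem \ref{support} holds in every fiber, at the geometric generic points of the supports.
\item[(d)] The cohomology of $Z$ is lisse over $R$ and commutes with base change. The constant sheaf and the dualizing complex of $Z_1$ are universally locally acyclic over $R$.
\item[(e)] The sheaf $\cO_Y$ and the modules $H^i(Y,\cO_Y)$ are flat over $R$. This is generic flatness, as $Y$ is proper over $\cA$.
\end{enumerate}

Fix a point $R\to\F_q$, with $q=p^e$, and lift it to $\mathbb W=W(\F_q)$. Until the end of Section \ref{comparison}, the letters $X,Z,\cA,\dots$ denote the fibers over $k=\overline\F_q$. A prime denotes the Frobenius twist, which is again a fiber over $R$. We write $F:X\to X'$ for the relative Frobenius of $X$, and $\Fr$ for the other relative Frobenius maps.

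The characteristic polynomial of the $p$-curvature defines a map
\[
\bar h:Z\longrightarrow\cA'\times\A^1 .
\]
It is proper by \cite{La2} and (S1). It is equivariant for $t(a,\lambda)=(t^p\cdot a,t\lambda)$, and it equals $\Fr\circ h$ at $\lambda=0$.

\subsection{A splitting module}
Cover the formal completion of $X_{\mathbb W}$ by affine open sets $X_i$ with \'etale coordinates $x$. Let $(x,y)$ be the resulting coordinates on $T^*X_i$. Let $\phi_i$ be the Frobenius lift $x\mapsto x^p$, $y\mapsto y^p$ of the graded algebra $\cS=\Sym T_X$. In the coordinates of $X_i$, put $z_{ij}=(\phi_ix-\phi_jx)/p$.

The inverse Cartier transform $C^{-1}(E,\theta)$ of a nilpotent Higgs bundle on $X'$ is obtained as follows \cite{OV,LSZ}. One equips $F^*E$ with the connection
\begin{equation}\label{LSZ}
\nabla^{\rm can}+\textstyle\sum_lF^*\theta_l\,x_l^{p-1}dx_l\quad\text{on }X_i,\qquad\text{and glues by }\exp(z_{ij}\cdot F^*\theta).
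\end{equation}

\begin{prop}\label{split}
Over an \'etale neighborhood $\cU$ of $0\in\cA'$, there is a line bundle $\mathcal B$ on $X\times_{X'}Y'$ with an integrable connection relative to $Y'$, whose $p$-curvature is $-F^*\eta'$. Over $0$ it is given by \eqref{LSZ}, with $y'$ in place of $\theta$.
\end{prop}
\begin{proof}
We construct $\mathcal B$ locally, and we show that the obstruction to gluing lifts to a torsion class in characteristic zero. That such a lift should exist is suggested by the Hodge--Tate gerbe of Drinfeld and Bhatt--Lurie.

\emph{Step 1.} In the coordinates of $X_i$, put
\[
I^{(u)}_{ij}=\sum_l\phi_i^u(y_l)\bigl(\phi_i^u(x_l)-\phi_j^u(x_l)\bigr),\qquad J^{(u)}=\check\delta I^{(u)}\qquad(u\geq0),
\]
where $\check\delta$ is the \v Cech differential. These cochains have degree $p^u$, and $I^{(0)}=0$.

For every $f\in\cS$, the element $\phi_j^u(f)$ is of the form $\sum_{v\leq u}p^vf_v^{p^{u-v}}$. Hence $\phi_j^{u+1}\equiv\phi\circ\phi_j^u\pmod{p^{u+1}}$ for any Frobenius lift $\phi$. Now $I^{(u)}_{ij}$ is the image under $(\phi_i^u,\phi_j^u)$ of an element of the ideal of the diagonal that represents $\eta$. So $J^{(u)}$ is the image of a fixed element of the square of the ideal of the triple diagonal. That ideal is mapped into $p\cS$. It follows that
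\[
I^{(u+1)}\equiv\phi I^{(u)}\pmod{p^{u+1}},\qquad J^{(u+1)}\equiv\phi J^{(u)}\pmod{p^{u+2}}.
\]
By the Dieudonn\'e--Dwork lemma, $\exp\gamma$ is integral if $p\gamma-\phi\gamma$ is divisible by $p$. Therefore
\[
g=\exp\sum_{u\geq1}p^{-u}I^{(u)},\qquad\beta=\exp\sum_{u\geq1}p^{-u-1}J^{(u)}
\]
are cochains with values in the graded completion $\widehat\cS$. We have $\check\delta g=\beta^p$, and $\log\beta$ is a coboundary in each degree after inverting $p$.

\emph{Step 2.} Let $\cR$ be the direct image of $\cO_Y$ on $X_{\mathbb W}$. It is a graded $\cS$-algebra with coherent graded pieces $\cR_v$. We claim that $\beta=\check\delta\epsilon$ in $\widehat\cR$, with $\epsilon\equiv1$ in degrees less than $p$. Suppose that $\beta/\check\delta\epsilon=1+b+\cdots$, where $b$ has degree $v\geq p$. Taking logarithms shows that the class of $b$ in $H^2(X_{\mathbb W},\cR_v)$ is torsion. It is zero by (e). So we can correct $\epsilon$ in degree $v$, and the claim follows by induction.

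\emph{Step 3.} We reduce modulo $p$. As $\phi_i^{u*}$ is divisible by $p^u$ on differential forms, we have
\[
d\log g_{ij}=\zeta_i-\zeta_j,\qquad\zeta_i=\sum_{u\geq1}p^{-u}\phi_i^{u*}\eta=\sum_l\sum_{u\geq1}y_l^{p^u}x_l^{p^u-1}dx_l .
\]
No $dy_l$ occurs, so $g_{ij}$ lies in $\cO_X[[y^p]]=F^*\widehat\cS'$, where $y'=y^p$. The $p$-curvature of $d+\zeta_i$ in the direction $\partial_l$ is $\zeta_{i,l}^p+\partial_l^{p-1}\zeta_{i,l}$, which telescopes to $-y'_l$. Moreover $\check\delta g=\beta^p$ is the image of the twist $\beta'\in\widehat\cS'$.

Thus $g/\epsilon'$ is a cocycle in $F^*\widehat\cR'$, and it glues the connections $d+\zeta_i$. This gives $\mathcal B$ over the completion of $\cA'$ at $0$. The algebra of $Y'_0$ vanishes in degrees $\geq n$, so we recover \eqref{LSZ} over $0$. We conclude by Grothendieck's existence theorem and Artin approximation.
\end{proof}

\subsection{Twisting connections}
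Let $(E,\nabla)$ be a flat $G$-bundle over a reduced base. Let $\psi$ be a horizontal section of $\ad E\otimes F^*\Omega^1_{X'}$ with commuting components, and let $F^*a$ be its characteristic polynomial. Consider a line bundle with integrable connection on $X\times_{X'}Y'_a$, given by $(g_{ij},\zeta_i)$. We twist $(E,\nabla)$ \emph{along $\psi$} by gluing the connections $\nabla+N\pr\zeta_i(\psi)$ with the automorphisms $\Pi(g_{ij})$.

These connections do glue: apply Lemma \ref{Pi} on the first neighborhood of the diagonal of $X$, where $\nabla$ identifies the two pullbacks of $\psi$. The terms involved commute, so the new connection is integrable and $\psi$ stays horizontal. The differential of $\Pi$ commutes with $p$-th powers. By Jacobson's formula, the $p$-curvature therefore changes by $N\pr$ of that of the line bundle. Choose $N'$ with $NN'\equiv-1\pmod p$. Then twisting by $\mathcal B^{N'}$ along $\psi$ adds $\psi$ to the $p$-curvature.

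In the same way, a line bundle on $Y'_a$ twists $\lambda$-connections along their $p$-curvature, for all $\lambda$, with $\zeta_i=0$. By (U), the elements of $\mathrm{Pic}^0(Y'_a)$ preserve $\mathfrak Z$.

\begin{prop}\label{iso}
\begin{enumerate}
\item After shrinking $\cU$, there is an isomorphism $c:Z'_0\times_{\cA'}\cU\to Z_1\times_{\cA'}\cU$ over $\cU$ that commutes with twisting by line bundles on $Y'$. Over $0$, we have $c(E,\theta)=C^{-1}(E,-\theta)$.
\item The pullbacks of $Z_1\to\cA'$ by $(a,t)\mapsto a$ and by $(a,t)\mapsto(1+t)\cdot a$ are isomorphic over an \'etale neighborhood of $\cA'\times\{0\}$ in $\cA'\times\A^1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Twist $(F^*E,\nabla^{\rm can})$ by $\mathcal B^{N'}$ along $F^*\theta$. This is an isomorphism between the reduced stacks of all objects; the inverse is the opposite twist followed by Cartier descent. Over $0$ it is $C^{-1}(E,-\theta)$, by Lemma \ref{Pi}. On the associated objects of rank $n$, the functor $C^{-1}$ is an exact equivalence that acts on $K$-theory classes as $F^*$. So it preserves and reflects semistability and the vanishing of Chern classes. By (U), the semistable substacks correspond near $0$. Automorphism groups are preserved, so the substacks $\mathfrak Z$ correspond. We then pass to moduli spaces.

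(2) Over the inverse image of $\cU$ by $(a,t)\mapsto t\cdot a$, twist a flat bundle with $p$-curvature $\psi$ by $\mathcal B^{N'}$ along $t\psi$. The result has $p$-curvature $(1+t)\psi$. This operation is invertible for $t\neq-1$, and it is the identity at $t=0$. We conclude by (U), as before.
\end{proof}

\subsection{Independence of \texorpdfstring{$\lambda$}{lambda}}
We call \emph{canonical} the following complexes on $Z$: the constant sheaf, the complexes that occur in its d\'evissage, and the direct images of the intersection complex and of the dualizing complex of $\bigsqcup_\tau\tW_\tau$. Shifts are normalized on the fibers over $\A^1$. These complexes are $\Gm$-equivariant and locally acyclic over $\A^1$. The isomorphisms of Proposition \ref{iso} respect them.

\begin{prop}\label{constant}
If $\mathcal F$ is canonical, then $\mathcal K=R\bar h_*\mathcal F$ is the pullback of a complex on $\cA'$.
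\end{prop}
\begin{proof}
Let $\mathcal K_0$ and $\mathcal K_1$ be the restrictions to $\lambda=0$ and $\lambda=1$. We have three properties.
\begin{enumerate}
\item[(i)] The complex $\mathcal K$ is equivariant and locally acyclic over $\A^1$, since $\bar h$ is proper.
\item[(ii)] The complexes $\mathcal K_1$ and $\mathcal K_0$ are isomorphic on $\cU$. Indeed $\mathcal K_0=\Fr_*Rh_*\mathcal F_0$ is isomorphic to the corresponding complex for $X'$, and we apply $c$.
\item[(iii)] The complex $\mathcal K_1$ is constructible for a $\Gm$-stable stratification. Indeed, stratify $\cA'$ by removing repeatedly the largest smooth open set on which the cohomology sheaves are lisse. This commutes with smooth pullback, so the strata are $\Gm$-stable by Proposition \ref{iso}(2).
\end{enumerate}
We show that these properties imply the result, by induction on a $\Gm$-stable closed set $\Sigma$ such that $\mathcal K$ is supported on $\Sigma\times\A^1$.

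Let $a$ be a geometric generic point of $\Sigma$. By (i) and (iii), the sheaves $\cH^j(\mathcal K)$ are lisse near $a\times\Gm$. The strict local ring of $\Sigma\times\A^1$ at $(a,0)$ is a discrete valuation ring with uniformizer $\lambda$. Its inertia group maps onto that of $\A^1$ at $0$, with a pro-$p$ kernel. Local acyclicity says that the stalk of $\cH^j(\mathcal K)$ at $(a,0)$ is the space of invariants of this kernel in the generic stalk. By (ii), the two stalks have the same dimension. So $\cH^j(\mathcal K)$ is lisse at $(a,0)$.

On $a\times\Gm$, the complex $\mathcal K$ is the pullback of $\mathcal K_1$ by $\lambda\mapsto\lambda^{-p}\cdot a$. This point tends to $0$ as $\lambda\to\infty$. By (ii) and the equivariance of $\mathcal K_0$, the sheaf $\cH^j(\mathcal K)$ is unramified at $\lambda=\infty$. It is therefore constant on $a\times\A^1$.

Pullback along $\A^1$ is fully faithful on derived categories. It follows that $\mathcal K$ is a pullback over a dense $\Gm$-stable open subset of $\Sigma$. The extension by zero of this part is again a pullback, hence locally acyclic. So the restriction of $\mathcal K$ to the complement satisfies (i)--(iii), and the induction applies.
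\end{proof}

We obtain a canonical isomorphism $\mathcal K_0\cong\mathcal K_1$, and identifications $H^*(Z_0)=H^*(Z)=H^*(Z_1)$. Put $K=Rh_*\mathcal F_0$, and let $K'$ be the corresponding complex for $X'$. Composing with $c^*$, we get on the henselization of $\cA'$ at $0$ an isomorphism
\[
\Phi_1:\Fr_*K=\mathcal K_0\cong\mathcal K_1\cong K'.
\]
It respects the d\'evissage, the decomposition by types, \eqref{invariants}, cup products and the duality pairings. Indeed, all of these are given by morphisms defined over $\A^1$ and respected by $c$. Repeating the construction for the $e$ successive twists of $X$, we obtain
\[
\Phi:\Fr_{q*}K\longrightarrow K .
\]
By contraction, the stalk of $K$ at $0$ is $H^*(Z_0,\mathcal F_0)$. So $\Phi$ acts on this space.

\section{Comparison with Frobenius}\label{comparison}
In this section we may replace $q$ by a power, which replaces $\Phi$ by a power. We assume that the $\tW_\tau$, their $\Gamma_\tau$-actions, and the maps $c$ with their lifts are defined over $\F_q$. Pullback by the Frobenius maps of $Z_0$ and of $\tW_\tau$ gives $\varphi:K\to\Fr_{q*}K$. On cohomology, $\varphi$ is the geometric Frobenius, so it commutes with $\Phi$. As $\Fr_{q*}$ is an equivalence, we regard $\Psi=\varphi\Phi$ as an automorphism of $K$ on the henselization of $\cA$ at $0$.

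\begin{theorem}\label{adams}
Let $K=Rh_*\IC_{\tW_\tau}$ and $2r=\dim W_\tau$. Then $q^{-r-j}\Psi$ has finite order on $\pH^j(K)$.
\end{theorem}

Let $S$ be a support of $K$. It is $\Gm$-stable. Let $a$ be a geometric generic point of its henselization at $0$. With the notation of \S\ref{supportsec}, it suffices to prove the assertion on $V^j$. We first compute $\Psi$ on classes of degree one and on cycles.

\begin{lemm}\label{degreeone}
On $H^1(Z_a)$ we have $o\circ\Psi=q\,(1\otimes\Psi)\circ o$.
\end{lemm}
\begin{proof}
Let $a'=\Fr(a)$, and let $A'$, $\mathcal P'$, $o'$ be the Frobenius twists of $A$, $\mathcal P$, $o$. Twisting by $\mathcal P'$ is defined on the whole family $\bar h^{-1}(a'\times\A^1)$, and it commutes with $c$. (It descends to moduli spaces up to a universal homeomorphism, which does not affect cohomology.) So $\Phi_1$ intertwines it at $\lambda=0$ with twisting by $\mathcal P'$ on $Z'_{a'}$.

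At $\lambda=0$ the $p$-curvature is $\theta^p$. Since $\Pi(g)$ depends only on the matrix $g(\theta)$, we are twisting there by the pullback of $\mathcal P'$ to $Y_a\times A'$. Its further pullback to $Y_a\times A$ is $\mathcal P^{\otimes p}$. Twisting $p$ times by $\mathcal P$ multiplies $o$ by $p$. Hence
\[
(\Fr_A^*\otimes1)\circ o'\circ\Phi_1=p\,(1\otimes\Phi_1)\circ o .
\]
By functoriality of Frobenius, we also have $o\circ\Fr^*=(\Fr_A^*\otimes\Fr^*)\circ o'$. The lemma follows by applying each identity $e$ times.
\end{proof}

Let $\mathbb L$ be the free abelian group on the $r$-dimensional components of $(\tW_\tau)_a$. Then $\mathbb L\otimes\Q_\ell$ is the stalk at $a$ of $\cH^{-2r-2s}(i^!Rh_*\omega_{\tW_\tau})$, so $\Psi$ acts on it.

\begin{lemm}\label{integral}
The operator $q^{r-s}\Psi^{-1}$ preserves $\mathbb L$.
\end{lemm}
\begin{proof}
We regard the elements of $\mathbb L$ as cycles of dimension $r+s$ over an \'etale open set of $S$. Frobenius has degree $q^{2r}$ on $\tW_\tau$, and degree $q^{r+s}$ on such a cycle. So $\varphi$ is $q^{r-s}$ times a bijection between components. It remains to show that $\Phi_1^{-1}$ preserves integral cycles. This is clear for $c$.

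Consider the Hodge family of $\tW_\tau$ over $S_1\times\A^1$, where $S_1$ is a small \'etale open set of $\Fr(S)$. Its fibers have dimension at most $r$, by contraction. Its Borel--Moore homology in degree $2(r+s+1)$ has a basis formed by the components of dimension $r+s+1$. By Proposition \ref{constant} for the dualizing complex, intersection with $\lambda=0$ and intersection with $\lambda=1$ are isomorphisms onto the spaces of cycles of dimension $r+s$. Both are given by integral matrices.

Over $\lambda\neq0$, the $\Gm$-action makes the family \'etale locally a product. So each component at $\lambda=1$ lies in exactly one component of the family, with multiplicity one. Being invertible, the matrix at $\lambda=1$ is a permutation matrix. Hence the map from $\lambda=1$ to $\lambda=0$ is integral.
\end{proof}

\subsection{Proof of Theorem \ref{adams}}
Choose $m$ such that $\Psi^m$ is the identity on $H^0(Z_a)$. By Lemma \ref{degreeone} and Theorem \ref{support}(1), we have on $V$
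\[
\Psi^m\alpha=q^m\alpha\Psi^m\quad(\alpha\in H^1(Z_a)),\qquad\Psi^m\xi=q^{2m}\xi\Psi^m .
\]
The operator $\Phi$ preserves the duality pairing, and $\varphi$ multiplies it by $q^{2r}$. So $(q^{r-s}\Psi^{-1})^m$ is an isometry of the form $\langle x,\xi^sy\rangle$ on $V^{-s}$. By Theorem \ref{support}(2) this form is definite, and by Lemma \ref{integral} the isometry preserves a lattice. It therefore has finite order. Since $V^j=H^1(Z_a)^{j+s}\cdot V^{-s}$, the operator $q^{-r-j}\Psi$ has finite order on $V^j$. \qed

\begin{coro}\label{trace}
For $m$ divisible enough, $\Tr(\Phi^m,H^*(Z_0))=\mathsf H_m(\overline\Q_{\ell,Z_0})$.
\end{coro}
\begin{proof}
By the d\'evissage, it suffices to treat one complex $\IC(\overline W_\tau,\cE)$, with the model given by \eqref{invariants}. Put
\[
\chi_j=\Tr\bigl(\varphi^{-m},(H^*(\cA,\pH^jK)\otimes\mathsf E)^{\Gamma_\tau}\bigr).
\]
The relative hard Lefschetz theorem \cite{BBD} gives $\chi_j=q^{-mj}\chi_{-j}$. By Theorem \ref{adams}, $\Phi^m=q^{m(r+j)}\varphi^{-m}$ on the $j$-th term. Hence the trace of $\Phi^m$ is
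\[
\sum_j(-1)^jq^{m(r+j)}\chi_j=q^{mr}\sum_j(-1)^j\chi_{-j}=q^{mr}\Tr\bigl(\varphi^{-m},\IH^*(\overline W_\tau,\cE)\bigr).
\]
By Poincar\'e duality this equals $q^{-mr}\Tr(\varphi^m,\IH_c^*(\overline W_\tau,\cE^\vee))$. Over $\C$, the local system $\cE$ has rational coefficients and finite monodromy, so $\cE^\vee\cong\cE$. Finally, two models with finite monodromy become isomorphic over a finite extension.
\end{proof}

\section{Counting local systems}\label{counting}
We return to the original $q$. Fibers over $k$ now carry a subscript $k$. Let $\varpi=p^{1/\nu}$ and $O=\mathbb W[\varpi]$. Let $U$ be the rigid generic fiber of the formal completion $\widehat Z_1$ of $Z_1$ over $O$. Its cohomology is taken over $\C_p$. Let $\cN\subseteq Z_{1,k}$ be the proper subvariety where the $p$-curvature is nilpotent. By (d), \cite[Theorem 3.5.13]{Hu} and Proposition \ref{constant},
\begin{equation}\label{ident}
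H^*(U)=H^*(Z_{1,k})=H^*(\cN)=H^*(Z_{0,k}).
\end{equation}

\subsection{The Verschiebung}
\begin{prop}\label{versch}
Frobenius pullback of connections defines a morphism $\mathsf V_1:U'\to U$, whose image specializes into $\cN$. Under \eqref{ident}, we have $\mathsf V_1^*=\Phi_1$.
\end{prop}
\begin{proof}
As in \cite{Sh,Xu}, we factor Frobenius pullback through $p$-connections. Let $Z'_p$ be the fiber of $Z'$ at $\lambda=p$. Its special fiber is the moduli space of Higgs bundles. Lift the coordinates of $h$ locally to functions $\tilde h$. Let $U'_p$ be the domain $|\tilde h|\leq|\varpi|$ in the generic fiber of $\widehat Z'_p$. By \eqref{nu} and the properness of $\Theta$, the map $\iota:(E,\nabla)\mapsto(E,p\nabla)$ sends $U'$ into $U'_p$.

Locally on $Z'_p$, write $\mathfrak Z'_p=[\Spec\Lambda/GL_b]$, and put $\Lambda_1=\Lambda[\tilde h/\varpi]\subseteq\Lambda[1/p]$. Let $(E,\nabla)$ be the universal $p$-connection over the completion $\widehat\Lambda_1$. By Cayley--Hamilton, $\nabla_l^n\equiv0\pmod\varpi$ for each coordinate direction $l$. As $p>4n\nu$, the operators $\nabla_l^u/u!$ are integral, tend to zero, and have positive valuation for $u\geq n$.

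We can therefore equip $\phi_i^*E$ with the connection induced by $p^{-1}d\phi_i\circ\nabla$, and glue by the Taylor series $\sum_Iz_{ij}^I\nabla^I/I!$. At closed points the result is \eqref{LSZ}, which is semistable. We obtain a morphism
\[
[\mathrm{Spf}\,\widehat\Lambda_1/GL_b]\longrightarrow\widehat Z_1,
\]
which on $k$-points is $c\circ(-1)$. Here we use that the pullback of a reducible connection is reducible.

The module $H^1(GL_b,\Lambda_1)$ is finitely generated over the invariants \cite{FvdK,vdK}. So it is killed by a power of $p$, and invariants commute with completion. The morphism therefore descends to a formal model $\mathfrak D$ of $U'_p$. We define $\mathsf V_1$ as its composite with $\iota$. The quotient map is universally closed, so the semisimple representative of each point of $U'_p$ belongs to the formal stack. Thus $\mathsf V_1$ is Frobenius pullback on semisimple objects and on their deformations.

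Let $\alpha\in H^*(Z_{1,k})$. By (d), the class $\Phi_1\alpha$ extends to a class $\alpha'$ on the Hodge space $Z'$ over $\cO_{\C_p}$. The special fiber of $\mathfrak D$ maps to the nilpotent cone of $Z'_{0,k}$, where $\alpha'$ restricts to $c^*\alpha$. The connected group $\Gm$ acts trivially on cohomology. Applying this to $-1$, we see that $\alpha$ and $\alpha'$ have the same pullback to $\mathfrak D_k$, hence to $U'_p$. Applying it to $p$, we get $\iota^*\alpha'=\alpha'|_{U'}$. So $\mathsf V_1^*\alpha=\Phi_1\alpha$.
\end{proof}

Composing $e$ such maps, we obtain $\mathsf V:U\to U$ with $\mathsf V^*=\Phi$.

\subsection{The fixed points}
\begin{prop}\label{companions}
The number of fixed points of $\mathsf V^m$ is $e_G^{\rm ss}(X,m)$ if $Z=M$, and it is $e_G^{\rm ss}(X,m)-e_G^{\rm irr}(X,m)$ for the other choice of $Z$. At a fixed point, $1$ is not an eigenvalue of $\mathsf V^m$ on the Zariski tangent space.
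\end{prop}
\begin{proof}
If $E$ is fixed, then $E$ is the semisimplification of its Frobenius pullback. Comparing lengths in rank $n$, we see that the pullback is already semisimple. So $E$ has a Frobenius structure, and it is convergent by Dwork's trick. Conversely, a convergent $F$-isocrystal has a coherent lattice \cite[Th\'eor\`eme 2.4.2]{Be}, hence a semistable lattice by Langton's theorem. By the finiteness in (S1), a $G$-structure on it defines a point of $U$. The fixed points are thus the semisimple convergent $G$-isocrystals fixed by the $m$-th power of Frobenius.

Let $C\subseteq X$ be a smooth complete intersection curve, which we may assume defined over $R$. Drinfeld \cite{Dr2} attaches to $C$ pro-semisimple groups $\widehat\Pi_\ell$ and $\widehat\Pi_p$, which map onto $\widehat\Z$. The representations of the two kernels are the semisimple Frobenius-periodic local systems on $\overline C$ and the semisimple Frobenius-periodic isocrystals. Indeed, an irreducible periodic object has a Frobenius structure with determinant of finite order, and its monodromy group is then semisimple (\cite[\S1.3]{De2}, \cite{Cr}).

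By \cite[\S7]{Dr2}, which rests on \cite{Laf,Ab}, the two groups are isomorphic over $\widehat\Z$, compatibly with companions. So their kernels have the same Frobenius-fixed conjugacy classes of homomorphisms to $G$, with the same centralizers. This proves the first assertion for $C$.

On both sides, restriction from $X$ to $C$ is fully faithful and preserves irreducibility, by the Lefschetz theorem for the special and the generic fiber. So a $G$-object on $C$ extends to $X$ in at most one way, and it extends if and only if the associated object of rank $n$ does. Companions exist on $X$ in both directions \cite{AE,Ke2}, so this condition is the same on both sides. This proves the first assertion.

For the second, we may replace $m$ by a multiple. The geometric monodromy group has finite index in a semisimple arithmetic monodromy group. So $E|_C$ comes from a homomorphism $\widehat\Pi_p\to G$ over $\F_{q^m}$. Then $\ad E$ is pure of weight $0$ \cite{Ab}, and $H^1(X,\ad E)\subseteq H^1(C,\ad E)$ is pure of weight $1$ \cite{Ke1}.

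Filter the completed local ring of $U$ by the order of vanishing on the stack. This filtration is preserved by $\mathsf V^m$. By (S3), its $u$-th graded piece is a quotient of $(\Sym^uH^1(X,\ad E)^\vee)^{\Aut E}$. So all eigenvalues on the cotangent space have nonzero weight.
\end{proof}

\subsection{A fixed point formula}
The next argument is modelled on Dold's fixed point index. The local computation is a form of Varshavsky's deformation to the normal cone.

\begin{prop}\label{lefschetz}
For every $m\geq1$, the number of fixed points of $f=\mathsf V^m$ is $\Tr(f^*,H^*(U))$.
\end{prop}
\begin{proof}
By Proposition \ref{companions} and quasi-compactness, the fixed locus is finite. Let $\omega$ be the dualizing complex of $Z_1$, and let $\delta\in H^0_\Delta(Z_1\times Z_1,\Q_\ell\boxtimes\omega)$ be the class of the diagonal. By (d), both are defined over $\cO_{\C_p}$ and commute with base change. The class $(f,\mathrm{id})^*\delta$ is supported on the fixed points. Its component at $x$ is an element $\mathrm{ind}_x(f)$ of $H^0_x(U,\omega)$, which equals $\Q_\ell$ by the comparison theorem \cite[\S3.8]{Hu}.

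Let $\mathrm{sp}:U\to Z_{1,k}$ be the specialization map. The closed set $\mathrm{sp}^{-1}(\cN)$ contains the fixed points, and $H^{-i}_{\mathrm{sp}^{-1}(\cN)}(U,\omega)=H_i(\cN)$ by local acyclicity. The image of $(f,\mathrm{id})^*\delta$ in $H_0(\cN)$ has degree $\sum_x\mathrm{ind}_x(f)$.

Choose a formal model of $U$ on which $(f,\mathrm{id})$ extends to a map to $\widehat Z_1\times\widehat Z_1$. Its special fiber maps to $\cN\times Z_{1,k}$. So this image is computed from the restriction of $\delta$ to
\[
H^0_{\cN\times\cN}(\cN\times Z_{1,k},\Q_\ell\boxtimes\omega)=\bigoplus_iH^i(\cN)\otimes H_i(\cN).
\]
That restriction is the diagonal class of the proper variety $\cN$. Let $(\alpha_k)$ be a homogeneous basis of $H^*(\cN)=H^*(U)$, and $(\alpha_k^\vee)$ the dual basis. The degree is then $\sum_k(-1)^{\deg\alpha_k}\langle f^*\alpha_k,\alpha_k^\vee\rangle$, which is the trace of $f^*$.

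It remains to show that $\mathrm{ind}_x(f)=1$. Consider a family $f_t$ of germs fixing $x$, parametrized by a connected smooth curve, with $1-df_t$ invertible at $x$. The section $x$ is then open in the fixed locus of the family. So the indices form a section of a constant sheaf, and they do not depend on $t$.

By (S3) and Artin approximation, we may identify the germ at $x$ with a weighted cone, in such a way that $f$ preserves the filtration by degree. The family $t^{-1}ft$, $|t|\leq1$, joins $f$ to a graded map $f_0$, without changing the tangent eigenvalues. The family $tf_0$, over the complement of a finite set in $\A^1$, joins $f_0$ to the constant map. The constant map has index $1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Consider first a point $R\to\F_q$. The assertions on $W_i$ and $\cL_i$ follow from Theorem \ref{types} and \eqref{invariants}. We take the models given by the components of the covers $\tW_\tau$ over $R$. Apply Propositions \ref{versch}, \ref{companions} and \ref{lefschetz} and Corollary \ref{trace} to the two choices of $Z$. This gives both formulas for all multiples $m$ of some integer $m_0$, which may depend on the point.

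We now remove this dependence. Each side is a sum $\sum\pm\alpha^m$, and the number of terms is bounded independently of the point. The left side is an integer for all $m\geq1$. After cancellation, its $\alpha$ therefore form a Galois-stable set, and they have bounded degree over $\Q$. On the right side, choose resolutions and normal crossings compactifications of the $\tW_\tau$ over $R$. Up to powers of $q$, the $\alpha$ are then Frobenius eigenvalues of smooth projective varieties with bounded Betti numbers. So they also have bounded degree \cite{De2}. If $\alpha^{m_0}=\alpha'^{\,m_0}$, then $\alpha/\alpha'$ is a root of unity of bounded degree, hence of bounded order. The formulas thus hold for all multiples of an integer that depends only on $R$.

Finally, let $\mathcal X\to B$ be as in the theorem. Choose a component of $B_{\rm red}$ that dominates $\Spec\Z$, and embed its function field in $\C$. We apply the above to the resulting complex variety, with $R$ large enough that $\Spec R$ maps to $B$. The image contains a dense open subset of the component. The $\F_q$-points of this subset lift to $R$ over extensions of bounded degree, so the theorem holds for them. By noetherian induction, we are left with a closed subset of $B$ lying over finitely many primes. We include these primes in $D$. \qed

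\end{document}
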